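# Nearly optimal polynomial-time approximation for submodular orienteering and group Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $\delta>0$ we give a deterministic polynomial-time $O(\log^{1+\delta}n)$-approximation for submodular orienteering in directed graphs. The algorithm handles time windows and does not violate the length budget. The best previous polynomial-time ratio was $2^{O(\sqrt{\log n\log\log n})}$. A ratio of $\log^{1-\delta}n$ is known to be impossible unless NP has quasi-polynomial Las Vegas algorithms.

As a consequence, group Steiner tree with $g$ groups has a polynomial-time $O(\log^{2+\delta}g)$-approximation in general graphs. This improves the long-standing $O(\log^2 n\log g)$ bound and matches the Halperin–Krauthgamer hardness up to the $\delta$ in the exponent. We also improve the best ratios for polymatroid Steiner tree, orienteering with time windows, adaptive TSP and adaptive submodular routing.

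## 1. Introduction

In **submodular orienteering** we are given a directed graph on $n$ vertices with nonnegative arc lengths, vertices $s,t$, a budget $B$, and a value oracle for a nonnegative monotone submodular function $f$ on the vertices. We seek an $s$–$t$ walk of length at most $B$ whose vertex set has maximum value. In the version with **time windows**, lengths are travel times, waiting is allowed, and a vertex counts only if it is visited during its window.

In **group Steiner tree** we are given an undirected graph with nonnegative edge costs and $g$ vertex sets, called groups. We seek a cheapest tree that meets every group.

### 1.1 Previous results

**Submodular orienteering.** The recursive greedy algorithm of Chekuri and Pál [6] gives an $O(\log n)$-approximation in quasi-polynomial time. They also show that a ratio of $O(\log^{1-\delta}n)$ is impossible unless NP has quasi-polynomial Las Vegas algorithms.

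In polynomial time, Rohwedder and Zenklusen [15] obtained ratio $O(n^\delta)$. Rohwedder [14] recently improved this to $2^{O(\sqrt{\log n\log\log n})}$. For closed tours in undirected graphs, the work of Călinescu and Zelikovsky [4] gives a constant fraction of the optimum while exceeding the budget by a factor $O(\log^{2+\delta}n)$.

With time windows, the best polynomial-time ratio was $O(\log^2n)$ even for additive rewards in undirected graphs. This is due to Bansal, Blum, Chawla and Meyerson [1]; see also [5].

**Group Steiner tree.** Garg, Konjevod and Ravi [8] gave an $O(\log n\log g)$-approximation on trees. With optimal tree embeddings [7], this gives $O(\log^2n\log g)$ in general graphs, which has remained the best polynomial-time ratio. Halperin and Krauthgamer [12] ruled out ratio $\log^{2-\delta}g$ under the assumption above. In quasi-polynomial time, ratios $O(\log^2g)$ [6] and $O(\log^2g/\log\log g)$ [9, 10] are known.

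**Adaptive routing.** Gupta, Nagarajan and Ravi [11] gave an $O(\log^2n\log M)$-approximation for adaptive TSP with $M$ scenarios. They showed that improving it would also improve group Steiner tree. Navidi, Kambadur and Nagarajan [13] introduced the more general adaptive submodular routing problem and met the same barrier.

### 1.2 New results

Logarithms are base 2 unless indicated, and we assume $n\ge4$. Let $\mathrm{OPT}_k$ be the best value of a feasible solution that collects at most $k$ vertices. Thus $\mathrm{OPT}_n$ is the optimum. Running times omit a fixed polynomial in the input length, and oracle answers have polynomial length.

**Theorem 1.** *Let $4\le k\le n$ and $2\le\lambda\le\log k$ be integers, and put $\Lambda=\log\log k/\log\lambda$. For directed submodular orienteering with time windows, a feasible solution of value at least $\mathrm{OPT}_k/\alpha$ can be found deterministically with either of the following guarantees:*

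* *(a) $\alpha=O(\lambda\log k/\log\lambda)$, in time $n^{O(\Lambda)}$;*
* *(b) $\alpha=O(\log k/\log\lambda)$, in time $n^{O(\lambda\Lambda)}$.*

Fix $0<\delta\le1$. The choice $\lambda=\max\{2,\lfloor\log^\delta k\rfloor\}$ gives $\Lambda\le2/\delta$. Together with the choice $\lambda=2$, this yields three guarantees:

1. ratio $O(\log^{1+\delta}k)$ in **polynomial time** $n^{O(1/\delta)}$;
2. ratio $O(\log k)$ in time $n^{O(\log\log k)}$;
3. ratio $O(\log k/\log\log k)$ in time $n^{O(\log^\delta k)}$.

The table lists the polynomial-time consequences, which are derived in Section 6. Here $\epsilon$ is the smallest positive marginal value of a scenario's coverage function.

| Problem | Previous ratio | This paper |
|---|---|---|
| Submodular orienteering | $2^{O(\sqrt{\log n\log\log n})}$ [14] | $O(\log^{1+\delta}n)$ |
| Group Steiner tree | $O(\log^2n\log g)$ [7, 8] | $O(\log^{1+\delta}\min\{n,g\}\cdot\log g)$ |
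| Polymatroid Steiner tree of rank $g$ | $O(\log^{2+\delta}n\log g)$ [4] | $O(\log^{1+\delta}\min\{n,g\}\cdot\log g)$ |
| Orienteering with time windows | $O(\log^2n)$, undirected [1] | $O(\log^{1+\delta}n)$, also directed |
| Adaptive TSP | $O(\log^2n\log M)$ [11] | $O(\log^{1+\delta}n\log M)$ |
| Adaptive submodular routing | $O(\log^{2+\delta}n\log(2M/\epsilon))$ [13] | $O(\log^{1+\delta}n\log(2M/\epsilon))$ |

Under the hardness assumption of [6, 12], this determines the threshold exponent of the logarithm for polynomial-time approximation. It is $1$ for submodular orienteering and $2$ for group Steiner tree.

### 1.3 The idea

Recursive greedy guesses the midpoint of the optimal walk and recurses on both halves. It takes quasi-polynomial time because it tries $n$ guesses at each of $\log n$ levels.

Suppose we give up the reward on a short stretch of the optimal walk. Then any vertex through which that stretch can be rerouted without delay is a valid splitting point. These vertices form an *ellipse*. If this ellipse fills a $1/D$ fraction of the ellipse of the current subproblem, then a precomputed list of about $D$ vertices contains a valid splitting point. Along a branch of the recursion, the ellipses shrink from size at most $n$ to size at least $1$. So the factors $D$ should telescope.

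There are two obstacles.

* The discarded stretches must be a $1/\operatorname{polylog}k$ fraction of the current subproblem. With $\lambda$-way splitting, each factor $D$ therefore spans $O(\Lambda)$ levels. The product becomes $n^{O(\Lambda)}$, which is polynomial when $\lambda=\log^\delta k$.
* The factor $D$ is determined at the splitting point, while telescoping takes place along a branch that may lead elsewhere. Section 4 chooses splitting points so that each branch pays only for its own decrease in ellipse size.

**Credit.** Telescoping ratios of volumes is familiar from metric embeddings [2, 3, 7]. The greedy recursion, indexing by reward, and guessing several splitting points at once come from [6]. The multiway dynamic program in Section 5 adapts [15, Appendix A], which [14] attributes to unpublished work of Fischer and Rohwedder. Eliminating tiny marginal values also appears in [14]. The new ingredients are the hub sets of Section 3 and the structure theorem of Section 4.

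## 2. Notation

Let $V$ be the vertex set and $d$ the shortest-path distance, which may be asymmetric or infinite. We assume $d(s,t)\le B$. Each vertex has a closed time window, which is $[0,\infty)$ if none is specified.

We may assume $f(\emptyset)=0$, since subtracting $f(\emptyset)$ only makes approximation harder. Write $f_X(S)=f(X\cup S)-f(X)$.

An **event** is a pair $(v,\tau)$ of a vertex and a finite time. Define
$$(u,\sigma)\preceq(v,\tau)\iff \sigma+d(u,v)\le\tau .$$
This relation is reflexive and transitive. A **visit** is an event $(v,\tau)$ with $\tau$ in the window of $v$.

A **route** from an event $x$ to an event $x'$ is a chain
$$x\preceq x_1\preceq\dots\preceq x_j\preceq x',\qquad j\ge0,$$
in which $x_1,\dots,x_j$ are visits. It *collects* the vertices of these visits. In set expressions, a route stands for the set it collects. We write $\operatorname{end}(S)$ for the time of the final event of a route $S$.

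A route $S$ from $x$ to $x'$ and a route $S'$ from $x'$ to $x''$ concatenate to a route $S\circ S'$ from $x$ to $x''$ that collects $S\cup S'$. The junction $x'$ need not be a visit.

A route is **feasible** if it goes from $(s,0)$ to $(t,\tau)$ with $\tau\le B$. Following shortest paths, and waiting when needed, turns it into a solution of at least the same value. Conversely, every solution gives a feasible route of the same value.

We fix the following parameters:
$$h=\lceil\log_\lambda(4k)\rceil,\qquad q=\lceil\log_\lambda(8h^2)\rceil,\qquad \beta=\lceil n^{(q+1)/h}\rceil,\qquad m=2\lambda+1,\qquad P=5h.$$
Then $h=O(\log k/\log\lambda)$, $q=O(\Lambda)$ and $\beta\ge2$. Moreover,
$$k\lambda^{-h}\le\tfrac14,\qquad 2h^2\lambda^{-q}\le\tfrac14,\qquad (q+1)\log_\beta n\le h. \tag{1}$$

## 3. Ellipses and hubs

An **ellipse with foci $(a,b)$** is a nonempty set of the form
$$\{w\in V:\ d(a,w)+d(w,b)\le\ell\}$$
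with $\ell$ finite. The ellipses with given foci form a chain under inclusion. Hence there are at most $n^3$ ellipses, and they can be listed in polynomial time.

For events $x=(a,\sigma)\preceq x'=(b,\tau)$, define
$$E(x,x')=\{w:\ x\preceq(w,\xi)\preceq x'\text{ for some time }\xi\}.$$
This is the ellipse with foci $(a,b)$ and $\ell=\tau-\sigma$. It is nonempty because it contains $a$. By transitivity,
$$x\preceq z\preceq z'\preceq x'\quad\Longrightarrow\quad E(z,z')\subseteq E(x,x'). \tag{2}$$

**Lemma 2 (hubs).** *For all $a,b\in V$ and all integers $1\le c\le P$, one can compute in polynomial time a set $H_c(a,b)\supseteq\{a,b\}$ of size $O(\beta^c\log^2n)$ with the following property. If $E$ is an ellipse with foci $(a,b)$, and $E'\subseteq E$ is an ellipse with any foci such that $|E'|\ge\beta^{-c}|E|$, then $H_c(a,b)$ meets $E'$.*

*Proof.* For $j=0,\dots,\lfloor\log n\rfloor$, let $W_j$ be the largest ellipse with foci $(a,b)$ whose size lies in $[2^j,2^{j+1})$, if there is one. Let $\mathcal F_j$ be the family of all ellipses that are contained in $W_j$ and have size at least $|W_j|/(2\beta^c)$.

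By averaging, for any subfamily of $\mathcal F_j$, some vertex of $W_j$ lies in at least a $1/(2\beta^c)$ fraction of its members. Since $|\mathcal F_j|\le n^3$, the greedy algorithm finds a hitting set for $\mathcal F_j$ of size at most $6\beta^c\ln n+1$. Let $H_c(a,b)$ be the union of these hitting sets and $\{a,b\}$.

Given $E$ and $E'$, choose $j$ with $|E|\in[2^j,2^{j+1})$. Then $E\subseteq W_j$ and $|W_j|<2|E|$, so $E'\in\mathcal F_j$. ∎

The next definition describes routes that can be built from hubs. The parameter $p$ limits the total amount of guessing along any branch.

**Definition.** Let $0\le p\le P$ be an integer. A route from $(a,\sigma)$ to $(b,\tau)$ is **$p$-simple** if one of the following holds:

* it has at most one visit; or
* for some integer $1\le c\le p$, it is a concatenation of at most $m$ routes that are $(p-c)$-simple, and all junctions are at vertices of $H_c(a,b)$.

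By induction, a $p$-simple route is also $p'$-simple whenever $p\le p'\le P$.

## 4. The structure theorem

**Theorem 3.** *Let $T^*$ be a feasible route with at most $k$ visits. There is a $P$-simple route $T$ from $(s,0)$ to $(t,B)$ that uses only visits of $T^*$ and satisfies $f(T)\ge f(T^*)/2$.*

The construction in this section is used only in the analysis. We assume $f(T^*)>0$, since otherwise the route with no visits works.

### 4.1 Parametrizing by reward

Let $x_1\preceq\dots\preceq x_{k'}$ be the visits of $T^*$, at vertices $v_1,\dots,v_{k'}$. Put
$$w_j=f(\{v_1,\dots,v_j\})-f(\{v_1,\dots,v_{j-1}\}).$$
These weights are nonnegative and sum to $f(T^*)$. By submodularity, every index set $Q$ satisfies
$$f(\{v_j:j\in Q\})\ge\sum_{j\in Q}w_j. \tag{3}$$

Partition $[0,1)$ into consecutive half-open intervals $Y_1,\dots,Y_{k'}$ of lengths $w_j/f(T^*)$. Some may be empty. For a nonempty interval $J\subseteq[0,1)$, let $\operatorname{first}(J)$ and $\operatorname{last}(J)$ be the visits $x_j$ with the smallest and the largest $j$ such that $Y_j$ meets $J$. If $J$ lies to the left of $J'$, then $\operatorname{last}(J)\preceq\operatorname{first}(J')$.

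A **cell of depth $i$** is an interval $[j\lambda^{-i},(j+1)\lambda^{-i})\subseteq[0,1)$ with $j$ an integer. Any two cells are disjoint or nested. Define $R([0,1))=V$, and for every other cell $C$ define
$$R(C)=E(\operatorname{first}(C),\operatorname{last}(C)).$$
These sets are nonempty. By (2), $C\subseteq C'$ implies $R(C)\subseteq R(C')$.

### 4.2 A deletion process

Initially all points of $[0,1)$ are alive. We delete cells in **stages** $i=1,\dots,h$.

In stage $i$, a **block** means a cell of depth $i+q$. For a block $J$, let $\widehat J$ be the cell of depth $i-1$ containing it. Call $J$ **$c$-rich** if
$$|R(J)|\ge\beta^{-c}\,|R(\widehat J)|.$$
Richness does not depend on what has been deleted.

Stage $i$ consists of rounds $(i,c)$ for $c=1,2,4,\dots,2^{\lceil\log h\rceil}$, in this order.

> **Round $(i,c)$.** In every cell of depth $i$ that contains a $c$-rich block, mark the leftmost and the rightmost $c$-rich block, whether or not they are alive. Delete each marked block that is still alive.

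Throughout stage $i$, the deleted set is a union of cells of depth at most $i+q$. So each block is either entirely alive or entirely deleted.

A block deleted by this rule is called a **gap**. Gaps are pairwise disjoint. A **piece** is a maximal interval of alive points. A piece present at the start of a round is **cut** in that round if it contains a new gap. Its **children** are the pieces inside it after the round. There may be no children.

**Lemma 4.** *At any time after the end of stage $i\ge1$, each piece has an adjacent gap on both sides. The piece and these two gaps lie in a single cell of depth $i$.*

*Proof.* By (1), $\beta^h\ge n$. So every block is rich in the last round of stage $i$. After that round, the first and the last block of each depth-$i$ cell $C$ are no longer alive.

A later piece that meets $C$ therefore lies in $C$ and touches neither end of $C$. Its two adjacent gaps exist and meet $C$. They are cells, and neither contains $C$, because $C$ still has alive points. Hence both lie inside $C$. ∎

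Thus a piece cut during stage $i$ lies in one cell of depth $i-1$; for $i=1$ this is trivial. That cell has $\lambda$ subcells of depth $i$. So **a cut creates at most $2\lambda$ gaps in the piece**.

**Lemma 5.** *If a piece $I$ is cut in round $(i,c)$ with $c\ge2$, then no block contained in $I$ is $(c/2)$-rich.*

*Proof.* Suppose $J\subseteq I$ is $(c/2)$-rich, and let $C$ be the depth-$i$ cell containing $J$. Let $J_1$ and $J_2$ be the leftmost and the rightmost $(c/2)$-rich blocks of $C$. Neither is alive after round $(i,c/2)$. Since $J$ is alive, it lies strictly between them, and so does the whole piece $I$.

Both $J_1$ and $J_2$ are also $c$-rich. Hence no block marked in round $(i,c)$ lies strictly between them. So $I$ is not cut in that round, a contradiction. ∎

Whenever a piece is cut in round $(i,c)$, we **charge** $c$ to each of its points.

**Lemma 6 (telescoping).** *Every point $y\in[0,1)$ is charged at most $P=5h$ in total.*

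*Proof.* Let $C_j$ be the depth-$j$ cell containing $y$, and put $\varphi_j=\log_\beta|R(C_j)|$. The sequence $\varphi_j$ is nonincreasing and lies in $[0,\log_\beta n]$. Put $D_i=\varphi_{i-1}-\varphi_{i+q}\ge0$.

Suppose $y$ is charged in round $(i,c)$ with $c\ge2$. The block $C_{i+q}$ lies in the piece being cut, so by Lemma 5 it is not $(c/2)$-rich. This means $c<2D_i$. Distinct powers of two smaller than $2D_i$ sum to at most $4D_i$. Including the round with $c=1$, stage $i$ therefore charges $y$ at most $1+4D_i$.

Each difference $\varphi_{j-1}-\varphi_j$ contributes to at most $q+1$ of the numbers $D_i$. So by (1),
$$\sum_{i=1}^hD_i=\sum_{i=1}^h\sum_{j=i}^{i+q}(\varphi_{j-1}-\varphi_j)\le(q+1)\log_\beta n\le h.$$
The total charge is at most $h+4h$. ∎

Call a piece **final** if it is present at the end of the process. Call a final piece **pure** if it lies in a single interval $Y_j$.

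**Lemma 7.** *The pure pieces have total length at least $1/2$.*

*Proof.* A round of stage $i$ deletes length at most $2\lambda^i\lambda^{-i-q}=2\lambda^{-q}$. There are $h(1+\lceil\log h\rceil)\le h^2$ rounds. By (1), the total deleted length is at most $1/4$.

By Lemma 4, each final piece lies in a cell of depth $h$. Fewer than $k$ such cells fail to lie in a single $Y_j$. By (1), their total length is at most $1/4$. ∎

### 4.3 Routing through hubs

We assign to every gap $J$ an event $\eta(J)$ satisfying
$$\operatorname{first}(J)\preceq\eta(J)\preceq\operatorname{last}(J). \tag{4}$$

For a piece $I$, let $\operatorname{in}(I)$ be the event of its left adjacent gap, or $(s,0)$ if $I$ starts at $0$. Let $\operatorname{out}(I)$ be the event of its right adjacent gap, or $(t,B)$ if $I$ ends at $1$. Once the adjacent gaps satisfy (4), we have
$$\operatorname{in}(I)\preceq\operatorname{first}(I)\preceq\operatorname{last}(I)\preceq\operatorname{out}(I). \tag{5}$$

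We choose the events in the order of the rounds. Suppose $I$ is cut in round $(i,c)$, and let $J\subseteq I$ be a new gap. The events $\operatorname{in}(I)$ and $\operatorname{out}(I)$ are already defined. Let $a$ and $b$ be their vertices. Then
$$R(J)\ \subseteq\ E(\operatorname{in}(I),\operatorname{out}(I))\ \subseteq\ R(\widehat J). \tag{6}$$

The first inclusion follows from (2) and (5). The second is trivial for $i=1$, where $R(\widehat J)=V$. For $i\ge2$, Lemma 4 places both gaps adjacent to $I$ inside $\widehat J$. Then (4) gives $\operatorname{first}(\widehat J)\preceq\operatorname{in}(I)$ and $\operatorname{out}(I)\preceq\operatorname{last}(\widehat J)$, and (2) applies.

The block $J$ is $c$-rich. So by (6), the ellipse $R(J)$ fills at least a $\beta^{-c}$ fraction of $E(\operatorname{in}(I),\operatorname{out}(I))$, which has foci $(a,b)$. Lemma 2 gives a vertex $w\in H_c(a,b)\cap R(J)$. By the definition of $R(J)$, some event at $w$ satisfies (4). Let $\eta(J)$ be such an event.

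### 4.4 Proof of Theorem 3

For each piece $I$ that occurs in the process, we construct a route $T(I)$ from $\operatorname{in}(I)$ to $\operatorname{out}(I)$, treating children before parents. Let $p(I)$ be the largest total charge that a point of $I$ receives from cuts of $I$ and its descendants. By Lemma 6, $p(I)\le P$. We show that $T(I)$ is $p(I)$-simple.

*Final pieces.* If $I$ is pure, with $I\subseteq Y_j$, let $T(I)$ have the single visit $x_j$. Otherwise let it have no visits. By (5) this is a route, and it is $0$-simple.

*Pieces that are cut.* Suppose $I$ is cut in round $(i,c)$. Let $J_1,\dots,J_r$ be its new gaps from left to right, so $r\le2\lambda$. By (4) and (5),
$$\operatorname{in}(I)\preceq\eta(J_1)\preceq\dots\preceq\eta(J_r)\preceq\operatorname{out}(I).$$
Each consecutive pair in this chain corresponds to one of the $r+1$ intervals left when the gaps are removed from $I$.

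* If that interval is nonempty, it is a child $I'$, and the pair is $\operatorname{in}(I'),\operatorname{out}(I')$. Join the pair by $T(I')$.
* If it is empty, join the pair by a route with no visits.

Let $T(I)$ be the concatenation of these $r+1\le m$ routes. Its junctions lie in $H_c(a,b)$, where $a,b$ are the vertices of $\operatorname{in}(I),\operatorname{out}(I)$. Also $p(I)\ge c$, and $p(I')\le p(I)-c$ for each child $I'$. So $T(I)$ is $p(I)$-simple.

Take $T=T([0,1))$. It is a $P$-simple route from $(s,0)$ to $(t,B)$. Let $Q$ be the set of indices $j$ such that $Y_j$ contains a pure piece. Then $T$ collects $v_j$ for every $j\in Q$. By Lemma 7, the intervals $Y_j$ with $j\in Q$ have total length at least $1/2$. By (3), $f(T)\ge f(T^*)/2$. ∎

## 5. The algorithm

It remains to compete with the best $P$-simple route.

### 5.1 Rounding values

Call a vertex **usable** if some feasible route has exactly one visit, at that vertex. This is easy to test. Every vertex collected by a feasible route is usable. From now on, visits are allowed only at usable vertices. All vertices remain available as junctions.

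Let $\mu$ be the largest value $f(\{v\})$ of a usable vertex. If there is no usable vertex, or $\mu=0$, the optimum is zero and we are done. Otherwise define
$$F(S)=f(S)+\frac{\mu}{n}|S|.$$
This function is monotone and submodular. For sets $X,S$ of usable vertices,
$$F_X(S)\in\{0\}\cup[\mu/n,\ 2n\mu].$$

Put $\theta=1+\frac1{(m+1)(P+1)}$. Divide the possible values into the buckets $\{0\}$ and $[\theta^j\mu/n,\ \theta^{j+1}\mu/n)$ for $j\ge0$. Only $A=O(mP\log n)$ buckets are needed.

Consider a list of routes with a common initial event and a common final vertex. The operation $\operatorname{Prune}_X$ groups the routes by the bucket of $F_X$, and keeps one route with the earliest end time from each group. At most $A$ routes remain. For every route $S$ of the original list, some remaining route $\tilde S$ satisfies
$$\operatorname{end}(\tilde S)\le\operatorname{end}(S),\qquad \theta F_X(\tilde S)\ge F_X(S). \tag{7}$$
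Times are never rounded.

### 5.2 The recursion

The following procedure returns at most $A$ routes from $(a,\sigma)$ to events at $b$.

> **Solve$(a,\sigma,b,X,p)$**
>
> 1. Let $L$ contain the earliest-ending route from $(a,\sigma)$ to $b$ with no visits. For each usable $v$, add the earliest-ending such route whose only visit is at $v$. Omit routes that do not exist.
>
> 2. For $c=1,\dots,p$, do the following with $H=H_c(a,b)$.
>    * Let $L_0(a)$ contain only the route from $(a,\sigma)$ to itself with no visits. Let $L_0(v)=\emptyset$ for $v\ne a$.
>    * For $j=1,\dots,m$ and each $v\in H$, set
>    $$L_j(v)=\operatorname{Prune}_X\big\{S\circ S':\ u\in H,\ S\in L_{j-1}(u),\ S'\in\text{Solve}(u,\operatorname{end}(S),v,X\cup S,p-c)\big\}.$$
>    * Add the routes in $L_1(b),\dots,L_m(b)$ to $L$.
>
> 3. Return $\operatorname{Prune}_X(L)$.

This is **variant (a)**. **Variant (b)** omits the pruning in step 2 and keeps the pruning in step 3.

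Put $\kappa=m$ for variant (a) and $\kappa=1$ for variant (b). Define
$$\alpha_p=\theta^{(m+1)(p+1)}(1+\kappa p).$$

**Lemma 8.** *Let $T$ be a $p$-simple route from $(a,\sigma')$ to $(b,\tau)$. Let $\sigma\le\sigma'$, and let $X$ be a set of usable vertices. Then* Solve$(a,\sigma,b,X,p)$ *returns a route $S$ with $\operatorname{end}(S)\le\tau$ and $\alpha_pF_X(S)\ge F_X(T)$.*

*Proof.* We use induction on $p$. If $T$ has at most one visit, step 1 finds a route that collects the same set and ends no later. The claim then follows from (7), since $\alpha_p\ge\theta$. This covers $p=0$.

Otherwise $T=T_1\circ\dots\circ T_r$ with $r\le m$, where for some $1\le c\le p$ each $T_j$ is $(p-c)$-simple. Say $T_j$ goes from $(u_{j-1},\tau_{j-1})$ to $(u_j,\tau_j)$. All the $u_j$ lie in $H_c(a,b)$. Consider this value of $c$ in step 2, and put $\alpha=\alpha_{p-1}\ge\alpha_{p-c}$.

We construct routes $S_j\in L_j(u_j)$ with $\operatorname{end}(S_j)\le\tau_j$. Let $S_0$ be the route in $L_0(a)$. Given $S_{j-1}$, put
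$$\gamma_j=F_{X\cup S_{j-1}}(T_j).$$
By induction, the call Solve$(u_{j-1},\operatorname{end}(S_{j-1}),u_j,X\cup S_{j-1},p-c)$ returns a route $S'$ that ends by time $\tau_j$ and has $F_{X\cup S_{j-1}}(S')\ge\gamma_j/\alpha$.

In variant (b), let $S_j=S_{j-1}\circ S'$. In variant (a), let $S_j$ be the route that (7) provides for this concatenation. In both cases $\operatorname{end}(S_j)\le\tau_j$ and
$$\theta F_X(S_j)\ge F_X(S_{j-1})+\gamma_j/\alpha .$$

Put $z_j=\theta^jF_X(S_j)$. Then $z_0=0$ and $z_j\ge z_{j-1}+\gamma_j/\alpha$. Consequently
$$\sum_{j=1}^r\gamma_j\le\alpha z_r,\qquad F_X(S_j)\le z_r\quad\text{for all }j\le r.$$

Let $U=S_1\cup\dots\cup S_r$. In variant (a), subadditivity gives $F_X(U)\le mz_r$. In variant (b), $U=S_r$. So $F_X(U)\le\kappa z_r$ in both cases. Since $U$ contains every $S_{j-1}$, monotonicity and submodularity give
$$F_X(T)\le F_X(U)+\sum_{j=1}^rF_{X\cup U}(T_j)\le F_X(U)+\sum_{j=1}^r\gamma_j\le(\kappa+\alpha)z_r .$$

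The route $S_r$ is added to $L$. By (7), step 3 returns a route $S$ with $\operatorname{end}(S)\le\tau$ and $\theta^{m+1}F_X(S)\ge z_r$. Finally, $\theta^{m+1}(\kappa+\alpha_{p-1})\le\alpha_p$. ∎

### 5.3 Proof of Theorem 1

Run Solve$(s,0,t,\emptyset,P)$. Consider the returned routes that end by time $B$, together with a feasible single-visit route of value $\mu$. Output the one with the largest $f$-value.

**Approximation ratio.** By the choice of $\theta$, we have $\alpha_P\le3(1+\kappa P)$. Since $F\ge f$, Theorem 3 and Lemma 8 give a feasible returned route $S$ with $F(S)\ge\mathrm{OPT}_k/(2\alpha_P)$. Also $F(S)\le f(S)+\mu$. So the output has value at least
$$\max\{f(S),\mu\}\ \ge\ \frac{F(S)}2\ \ge\ \frac{\mathrm{OPT}_k}{12(1+\kappa P)}.$$
The ratio is $O(\lambda h)$ in variant (a) and $O(h)$ in variant (b), as claimed.

**Running time of variant (a).** For a given $c$, step 2 makes at most $mA|H_c(a,b)|^2$ recursive calls. Both $m$ and $P$ are $O(\log n)$. So by Lemma 2 this number is at most $K^c$, for some $K=\beta^2(\log n)^{O(1)}$ that does not depend on $c$.

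Let $N(p)$ be the largest possible size of the recursion tree of a call with parameter $p$. Then
$$N(p)\le1+\sum_{c=1}^pK^cN(p-c).$$
It follows by induction that $N(p)\le(2K)^p$, because
$$1+\sum_{c=1}^pK^c(2K)^{p-c}=1+(2K)^p-K^p\le(2K)^p .$$

We have $\beta^h\le2^hn^{q+1}$ and $P=5h$. Therefore
$$N(P)\le(2K)^{5h}\le n^{10(q+1)}(\log n)^{O(h)}.$$
For $4\le k\le n$ we have $\log k/\log\log k=O(\log n/\log\log n)$. Hence
$$h\log\log n=O\!\left(\frac{\log k\,\log\log n}{\log\lambda}\right)=O(\Lambda\log n).$$
Together with $q=O(\Lambda)$ and $\Lambda\ge1$, this gives $(2K)^{5h}=n^{O(\Lambda)}$.

**Running time of variant (b).** For a given $c$, the lists $L_j(\cdot)$ contain at most $(A|H|)^j$ routes in total. So step 2 makes at most $m(A|H|)^m\le K^{cm}$ calls. The same recurrence, with $K^m$ in place of $K$, gives $N(P)\le(2K^m)^{5h}=n^{O(\lambda\Lambda)}$.

**Other work.** Charge the processing of each returned list to the call that returned it. Drop repeated visits to a vertex, so that routes have at most $n$ visits. Every computed time is a sum of $O(N(P))$ distances and at most one window endpoint, so it has polynomial bit length. The work per call is therefore polynomial. ∎

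## 6. Consequences

Throughout this section, $0<\delta\le1$ is fixed.

### 6.1 Group and polymatroid Steiner tree

In **polymatroid Steiner tree** we are given an undirected graph with edge costs and an integer-valued monotone submodular function $f$ with $f(\emptyset)=0$ and $f(V)=g$. We seek a cheapest tree whose vertex set has value $g$. Group Steiner tree is the case in which $f(S)$ counts the groups that meet $S$. In the bounds below, read $g$ as $\max\{g,4\}$.

**Theorem 9.** *Polymatroid Steiner tree, and hence group Steiner tree, has deterministic approximation algorithms with the following guarantees:*

1. *ratio $O(\log^{1+\delta}\min\{n,g\}\cdot\log g)$ in time $n^{O(1/\delta)}$;*
2. *ratio $O(\log^2g)$ in time $n^{O(\log\log g)}$;*
3. *ratio $O(\log^2g/\log\log g)$ in time $n^{O(\log^\delta g)}$.*

*The same guarantees hold for finding a shortest closed walk of value $g$ in a directed graph.*

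*Proof.* Scale the costs to integers, and let $C^*$ be the optimal cost. Try every vertex as the root $s$. As the budget $B$, try $0$ and every power of two up to four times the total edge cost. In some trial, $s$ lies in an optimal tree and $2C^*\le B\le4C^*$. Consider that trial.

Put $k=\max\{4,\min\{n,g\}\}$. Since $f$ is integer-valued and submodular, the optimal tree contains a set $Z$ of at most $k$ vertices with $f(Z)=g$. To find one, scan its vertices and keep those that increase the value. Doubling the tree gives a closed walk from $s$, of length at most $B$, that collects $Z$. So for every set $X$, the orienteering instance with objective $f_X$ and $t=s$ has $\mathrm{OPT}_k=g-f(X)$.

Start with $X=\emptyset$. Repeatedly apply Theorem 1 to $f_X$ and add the collected vertices to $X$. Each iteration multiplies $g-f(X)$ by at most $1-1/\alpha$. After $\lfloor\alpha\ln g\rfloor+1$ iterations this integer is less than $1$, so it is zero. Trials that have not finished by then are abandoned.

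All the walks contain $s$, so their union is connected. A spanning tree of the union costs $O(\alpha\log g)\,C^*$. Return the cheapest tree over all successful trials. The three parameter choices listed after Theorem 1 give the three guarantees.

For directed closed walks, use the optimal walk in place of the doubled tree, and concatenate the walks found. The optimum is at most $n$ times the total arc length, so polynomially many budgets again suffice. ∎

### 6.2 Orienteering with time windows

Additive rewards are a special case of Theorem 1. Taking $k=n$ gives a polynomial-time $O(\log^{1+\delta}n)$-approximation for orienteering with time windows, in both directed and undirected graphs. For unit rewards, trying every $k$ gives ratio $O(\log^{1+\delta}(2+\mathrm{OPT}))$.

### 6.3 Adaptive routing

In **adaptive submodular routing** [13], an unknown scenario $i$ is drawn from a known distribution on $M$ scenarios. Each scenario has a monotone submodular function $f_i$ with $f_i(\emptyset)=0$ and $f_i(V)=1$. It also determines the feedback observed at each vertex. A vehicle starts at a root in a symmetric metric and moves adaptively. The goal is to minimize the expected distance travelled until the visited set has $f_i$-value $1$. Let $\epsilon$ be the smallest positive marginal value of any $f_i$.

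We use the following reduction.

> **Theorem** (Navidi, Kambadur and Nagarajan [13, Theorem 3.1]). Suppose that, given a metric, a root, a monotone submodular function and a bound $B$, one can find a rooted tour of length at most $\sigma B$ whose value is at least $1/\rho$ times that of the best rooted tour of length at most $B$. Then adaptive submodular routing has an $O(\sigma\rho(1+\log M+\log\frac1\epsilon))$-approximation that uses this algorithm as a subroutine.

Theorem 1, with $s=t$ and $k=n$, supplies $\sigma=1$ and $\rho=O(\log^{1+\delta}n)$ in polynomial time.

By [11] and [13, Section 4.9], adaptive TSP reduces with constant loss to the case $1/\epsilon\le M$. By [13, Section 4.10], the adaptive traveling repairman problem reduces to the case $\epsilon=1$ with at most $Mn$ scenarios. This gives the following.

**Corollary 10.** *There are polynomial-time algorithms with the following approximation ratios:*

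* *$O(\log^{1+\delta}n\cdot\log(2M/\epsilon))$ for adaptive submodular routing;*
* *$O(\log^{1+\delta}n\cdot\log M)$ for adaptive TSP with $M\ge2$ scenarios;*
* *$O(\log^{1+\delta}n\cdot\log(Mn))$ for the adaptive traveling repairman problem.*

Up to a factor of two, adaptive submodular routing contains rooted group Steiner tree as the case $M=1$, $\epsilon=1/g$. The hardness result of [12] also holds with the input size in place of $g$. So the exponent $1+\delta$ in the first bound cannot be replaced by $1-\delta$ unless NP has quasi-polynomial Las Vegas algorithms.

## 7. What remains open

Our ratios $O(\log n)$ for submodular orienteering and $O(\log^2g)$ for group Steiner tree need a doubly logarithmic exponent in the running time. We do not know whether these exact ratios are attainable in polynomial time.

The structure theorem uses the linear order of a walk, which lets a discarded stretch be replaced by a single hub. It does not extend as stated to arborescences, and it gives no new bound for directed Steiner tree.
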